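\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\mc}{\mathcal}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\pt}{\mathrm{pt}}

\title{Exterior products with the Ceresa cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an injectivity theorem for Griffiths groups with rational coefficients. Given any smooth projective variety $X$, exterior product with the Ceresa cycle of a very general curve of genus at least three is injective on the cycles of $X$ modulo algebraic equivalence. Nothing is assumed about the cohomological invariants of these cycles.
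\end{abstract}

\maketitle

\section{Introduction.}

Let $X$ be a smooth projective complex variety. We write $\CH(X)$ for its Chow ring tensored with $\Q$, $A(X)$ for the quotient by algebraic equivalence, and $\Griff(X)\subset A(X)$ for the Griffiths group of homologically trivial classes. A statement holds for a very general member of a family if it holds outside countably many proper closed subsets of the base.

Let $C$ be a curve of genus $g$, embedded in its Jacobian $J$, and let $C^-$ be its image under $-1$. The \emph{Ceresa cycle} $C-C^-$ is homologically trivial, and it is non-zero in $A(J)$ when $C$ is very general and $g\ge3$, [Ce]. This article concerns its behaviour under exterior products.

\begin{definition}
Let $Y$ be smooth and projective. A class $c\in A(Y)$ is \emph{faithful on $X$} if the map $A(X)\to A(Y\times X)$, $z\mapsto c\times z$, is injective.
\end{definition}

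A numerically non-trivial class is faithful on every $X$: one recovers $z$ by intersecting with a complementary cycle and projecting. For a homologically trivial class this argument is unavailable, and the Abel--Jacobi map does not replace it, because a product of two homologically trivial cycles has trivial Abel--Jacobi invariant. The problem is whether there is a family of homologically trivial classes whose very general member is faithful on any given $X$.

Theorems of this kind are known for torsion classes. Schoen [Sc] proved that torsion points of a very general elliptic curve embed the Chow groups of $X$ modulo $n$ into those of the product. Schreieder [Sch] proved an analogue for algebraic equivalence and $n=2$, using the canonical class of a very general Enriques surface, and Alexandrou [Al] extended it to all $n$. These statements become empty after tensoring with $\Q$. With rational coefficients, Rosenschon and Saito [RS] obtained non-vanishing of exterior products modulo rational equivalence, under Hodge-theoretic hypotheses on the factors. Abel--Jacobi trivial classes in Griffiths groups were detected by Nori [No93], Fakhruddin [Fa] and Voisin [Vo]. Their methods use the cohomology class of a spread of the cycle, so they do not apply to an arbitrary factor $z$. To our knowledge, no family as above was known. In Section \ref{SecMain} we prove the following.

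\begin{theorem}\label{main}
Let $X$ be a smooth projective complex variety and let $g\ge3$. For a very general curve $C$ of genus $g$ and every $p$, the map
$$A^p(X)\longrightarrow \Griff^{p+g-1}(J\times X),\qquad z\longmapsto (C-C^-)\times z,$$
is injective.
\end{theorem}

Ceresa's theorem is the case where $X$ is a point. Section \ref{SecAppl} contains two applications. The first extends Nori's theorem [No89] that the Griffiths group of the generic abelian threefold is infinite-dimensional.

\begin{theorem}\label{nori}
Let $\Omega$ be an algebraic closure of $\C(\mc A_3)$ and let $B/\Omega$ be the generic principally polarized abelian threefold. There is an infinite-dimensional subspace $N\subset\Griff^2(B)$ such that $N\otimes A(X)\to A(B\times X_\Omega)$ is injective for every smooth projective complex variety $X$.
\end{theorem}

The second concerns Beauville's tautological ring [Be04]. Let $C_{(s)}$ be the components of $[C]$ for the Beauville grading [Be86], let $\mc F$ be the Fourier transform, and put $p_i=\mc F(C_{(i-1)})\in A^i(J)$. Let $I_g\subset\Q[x_1,x_2,\ldots]$ be the ideal of relations among the $p_i$ on a very general Jacobian of genus $g$. A conjectural description of $I_g$ is due to Polishchuk [Po]. We obtain the following constraint, valid in all Beauville degrees.

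\begin{theorem}\label{taut}
Let $g\ge1$. If $R\in I_{g+3}$, then $\partial R/\partial x_2\in I_g$.
\end{theorem}

\begin{remark}
The proof of Theorem \ref{main} constructs a left inverse and uses no Hodge theory. We specialize to a curve of genus three with three elliptic quotients, of the kind studied in [Bl84, BST], and degenerate the quotients one at a time. That the Ceresa cycle gives rise to classes in $K_1$ and $K_2$ under degeneration goes back to Collino [Co]; see also [dA]. The boundary of $K_2$ at a polygon fibre is used in [BG]. Totally degenerate curves detect the Ceresa cycle in the tropical work of Zharkov [Zh] and, $\ell$-adically, in the work of Shnidman and Sweeting [SS]. What we add is a form of these degenerations that is defined on all cycles, allows an arbitrary factor $X$, and respects algebraic equivalence.
\end{remark}

\subsection*{Notation and conventions}
The letter $k$ denotes an algebraically closed field of characteristic zero. Varieties are quasi-projective. All Chow groups, higher Chow groups and Milnor $K$-groups are tensored with $\Q$. Pull-backs along projections are usually omitted from the notation. For a cycle $c$ on an abelian variety, $c^-=(-1)^*c$. We use two standard facts: the groups $A^p$ are unchanged by an extension of algebraically closed fields, and specialization in a smooth projective family preserves algebraic equivalence; see [Fu, \S\S10.3, 20.3].

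\section{Residues and algebraic equivalence.}\label{SecRes}

\subsection{Higher Chow groups}\label{hcg}
We recall what we need about Bloch's groups $\CH^p(Y,n)$; see [Bl86, Bl94, MVW], and [De, \S4] for residues. For smooth $Y$ they form a ring, graded commutative with respect to $n$, with pull-backs, proper push-forwards and the projection formula. They commute with the limits that occur in passing to a local ring or to a larger ground field.

A unit $f$ defines a class $\{f\}\in\CH^1(Y,1)$, and $\{f_1,\ldots,f_n\}$ denotes the product of such classes. For a field $F$ we have $\CH^n(F,n)=K_n^M(F)$ and $\CH^1(F,2)=0$. By localization, if $Y$ is a smooth curve over $F$, then $\CH^2(Y,2)$ is the subgroup of $K_2^M(F(Y))$ on which all tame symbols vanish. Pulling back from open subsets of $\bP^1$, we deduce that
\begin{equation}\label{steinberg}
\{f,f\}=0,\qquad \{1+f,f\}=0
\end{equation}
on any smooth variety on which the entries are units. If $u$ is the coordinate on $\Gm$, then
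\begin{equation}\label{gm}
\CH^p(\Gm\times Y,n)=\CH^p(Y,n)\oplus\{u\}\cdot\CH^{p-1}(Y,n-1).
\end{equation}

For a smooth divisor $D$ in a smooth variety $W$, the localization sequence gives a \emph{residue}
$$\partial_D\colon\CH^p(W\setminus D,n)\to\CH^{p-1}(D,n-1).$$
On Milnor $K$-groups it is the tame symbol. With the usual sign convention, it has the following properties.

\begin{itemize}
\item[(R1)] If $\varphi\colon W'\to W$ satisfies $\varphi^*D=mD'$, with $W'$ and $D'$ smooth, then $\partial_{D'}\varphi^*=m\,\varphi^*\partial_D$.
\item[(R2)] $\partial_D\{f\}=\ord_Df$, and $\partial_D(\alpha\beta)=\partial_D(\alpha)\,\beta|_D$ if $\beta$ is defined on $W$. In particular, $\partial_D(\{f\}\alpha)=-\{f|_D\}\,\partial_D\alpha$ if $f$ is a unit on $W$.
\item[(R3)] Residues commute with push-forward along smooth projective morphisms.
\item[(R4)] Let $D_1,D_2$ be smooth subvarieties of codimension one in $W$, meeting along a smooth divisor $P$ of each. We allow $W$ to be singular along $P$. Then $\partial_P\partial_{D_1}+\partial_P\partial_{D_2}=0$ on classes defined on $W\setminus(D_1\cup D_2)$.
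\end{itemize}

To see (R4), note that the two residues come from a single class on $D_1\cup D_2$. The boundary map of the pair $(D_1\cup D_2,P)$ therefore kills them.

\begin{definition}
Let $Y$ be smooth over $k$. A class in $\CH^p(Y,n)$ is \emph{algebraically trivial} if it is a sum of classes $\Gamma_{s_1}-\Gamma_{s_0}$, where $T$ is a smooth connected curve, not necessarily complete, $s_0,s_1\in T(k)$, and $\Gamma\in\CH^p(T\times Y,n)$.
\end{definition}

For $n=0$ this is the usual notion. Taking $T=\Gm$, we see that $\{a\}\alpha$ is algebraically trivial for every $a\in k^\times$ and every $\alpha$.

\subsection{Normalized residues}\label{normalized}
Let $\mc Y\to\bA^1=\mathrm{Spec}\,k[t]$ be a smooth morphism with fibre $Y_0$ over $0$. By a \emph{place} of a finitely generated extension $F$ of $k(t)$ we mean a discrete valuation ring $O$, essentially of finite type over $k$, with fraction field $F$ and with $t$ in its maximal ideal. Let $\kappa$ be its residue field. Dividing the residue along the closed fibre of $\mc Y_O$ by $\ord_O(t)$, we obtain
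$$\partial_O\colon \CH^p(\mc Y_F,n)\to\CH^{p-1}(Y_{0,\kappa},n-1).$$
By (R1), these normalized residues are compatible with extensions of places.

Let $K$ be an algebraic closure of $k(t)$, and fix a valuation $v$ of $K$, trivial on $k$, with $v(t)=1$. Passing to the limit over finite extensions of $k(t)$ gives
$$\partial\colon\CH^p(\mc Y_K,n)\to\CH^{p-1}(Y_0,n-1).$$
This map does not respect algebraic equivalence, since $\{t\}$ is algebraically trivial over $K$ and $\partial\{t\}=1$. The next proposition gives a condition on a family under which it does.

\begin{proposition}[Rigidity]\label{rigidity}
Let $F\subset K$ be finite over $k(t)$, let $T$ be a smooth geometrically connected curve over $F$, and let $\gamma\in\CH^p(\mc Y\times_{\bA^1}T,n)$. Assume that
\begin{equation}\label{adm}
\partial_O(\{t\}\gamma)=0\quad\text{for every place $O$ of $F(T)$.}
\end{equation}
Then $\partial\gamma_{s_1}-\partial\gamma_{s_0}$ is algebraically trivial for all $s_0,s_1\in T(F)$.
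\end{proposition}

\begin{proof}
Let $S$ be a smooth curve with function field $F$ containing the centre $o$ of $v$. We may shrink $S$ around $o$. Choose a smooth surface $\mc T$, projective over $S$, whose generic fibre is the smooth completion $\overline T$ of $T$. Let $H$ be the closure of $\overline T\setminus T$. After blowing up, the union of $H$, the fibre $\mc T_o$ and the sections $s_0,s_1$ has simple normal crossings. The class $\gamma$ extends over the complement of $\mc T_o\cup H$.

Let $T_i$ be the components of $\mc T_o$ and put $m_i=\ord_{T_i}(t)$. Let $T_i^\circ$ be the complement in $T_i$ of $H$ and of the other components. Set
$$\delta_i=\frac1{m_i}\,\partial_{T_i}\gamma\ \in\ \CH^{p-1}(T_i^\circ\times Y_0,n-1).$$
The fibres of $\delta_i$ have a common class $d_i$ modulo algebraic equivalence. Each section $s\in\{s_0,s_1\}$ meets $\mc T_o$ transversally at a point of some $T_i^\circ$, and then $m_i=\ord_o(t)$. By (R1), $\partial\gamma_s$ is the fibre of $\delta_i$ at that point. Since $\mc T_o$ is connected, it suffices to show that $d_i=d_j$ when $T_i$ and $T_j$ meet at a point $P$.

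Choose local equations $\pi_i,\pi_j$ of $T_i,T_j$ at $P$, and write $t=\mu\,\pi_i^{m_i}\pi_j^{m_j}$ with $\mu$ a unit. Rescaling $\pi_i$ by a constant, we may assume that $\mu(P)=1$. Put
$$e_i=\partial_P(\{\pi_j\}\delta_i),\qquad e_j=\partial_P(\{\pi_i\}\delta_j).$$
We claim that $e_i$ represents $d_i$. The class $\delta_i-\{\pi_j\}\,\partial_P\delta_i$ has no residue at $P$, so it extends over a neighbourhood of $P$ in $T_i$. By (R2) and \eqref{steinberg}, the fibre of the extension at $P$ is $e_i$. Its fibre at a nearby point $Q$ differs from that of $\delta_i$ by $\{\pi_j(Q)\}\,\partial_P\delta_i$, which is algebraically trivial. This proves the claim. In the same way, $e_j$ represents $d_j$.

Write $\Delta=\partial_P\partial_{T_i}$, which equals $-\partial_P\partial_{T_j}$ by (R4). By (R2),
$$\Delta(\{\pi_j\}\gamma)=-m_ie_i,\qquad \Delta(\{\pi_i\}\gamma)=m_je_j,\qquad \Delta(\{\mu\}\gamma)=0.$$
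Applying \eqref{adm} to the local ring of $\mc T$ along $T_i$, we get
$$0=\Delta(\{t\}\gamma)=m_im_j(e_j-e_i).$$
Hence $d_i=d_j$.
\end{proof}

\section{Injectivity of the exterior product.}\label{SecMain}

\subsection{A family of elliptic curves}\label{family}
Let $\mc E\subset\bP^1\times\bP^1\times\bA^1$ be the family of curves of bidegree $(2,2)$ given by
\begin{equation}\label{curve}
uw=t\,(1+u)^2(1+w)^2,
\end{equation}
and let $E$ be its generic fibre. Put
$$h(u)=\frac{4u}{(1+u)^2},\qquad r(u)=\frac{1-u}{1+u},$$
so that $r(u)^2=1-h(u)$ and $r(1/u)=-r(u)$. Equation \eqref{curve} reads $h(u)h(w)=16t$. Thus $E$ is the fibre product of two double covers of the line with coordinate $h(u)$, branched over $\{1,\infty\}$ and $\{0,16t\}$. In particular, it is a smooth curve of genus one.

The fibre of $\mc E$ over $0$ is the reduced square formed by the lines $u=0,\infty$ and $w=0,\infty$. Remove from $\mc E$ the fibre over $1/16$ and the three sides of the square other than $w=0$. The result is a smooth family $\mc G\to\bA^1$ with generic fibre $E$, whose fibre over $0$ is $\Gm$ with coordinate $u$.

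The involutions $(u,w)\mapsto(1/u,w)$ and $(u,w)\mapsto(w,u)$ generate a dihedral group of order $8$ acting on $\mc E$. We call a class \emph{odd} if both involutions change its sign, and we denote by $\varepsilon$ the projector onto odd classes.

The functions $u,w,1+u,1+w$ are units on $E$ outside the set
$$Z=\{(0,-1),\ (\infty,-1),\ (-1,0),\ (-1,\infty)\}.$$
The tame symbols of $\{u,w\}$ at these points are powers of $-1$. Hence this symbol extends uniquely to a class
$$\xi\in\CH^2(E,2),$$
and $\xi$ is odd. We take $(-1,0)$ as the origin of $E$. Then $-1$ is the involution $u\mapsto1/u$. The involution $\iota\colon(u,w)\mapsto(1/u,1/w)$ has no fixed point on $E$, so it is a translation of order two.

\subsection{Two operators}\label{operators}
Let $Y$ be smooth and projective over $k$, let $K$ be as in Section \ref{normalized}, and let $\pr\colon E_K\times Y_K\to Y_K$ be the projection. Using the residue $\partial$ of the constant family $\bA^1\times Y$, define
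$$\Psi\colon \CH^{p}(E_K\times Y_K,n)\to\CH^{p}(Y,n+1),\qquad \Psi(\alpha)=\partial\,\pr_*(\xi\alpha).$$
Using the residue $\partial$ of the family $\mc G\times Y$, followed by the residue at $u=0$ on $\Gm\times Y$, define
$$\Theta\colon \CH^{p+2}(E_K\times Y_K,n+2)\to\CH^{p}(Y,n),\qquad \Theta(\alpha)=\partial_{u=0}\,\partial(\varepsilon\alpha).$$

By (R1) and (R2), both operators commute with exterior product by a cycle defined over $k$. Both change sign when composed with the involution $-1$ of $E$. Since $w$ vanishes to order one along the special fibre of $\mc G$, we have $\partial\xi=-\{u\}$, and so
\begin{equation}\label{thetaxi}
\Theta(\xi)=-1.
\end{equation}

\subsection{A curve of genus three}\label{genus3}
Consider the tower of algebraically closed fields
$$k_0=k,\qquad k_i=\overline{k_{i-1}(t_i)}\quad(i=1,2,3).$$
Fix a valuation $v_i$ of $k_i$, trivial on $k_{i-1}$, with $v_i(t_i)=1$. Let $E_i$ be the curve \eqref{curve} with $t=t_i$. We denote its coordinates, its symbol and the associated operators by $u_i,w_i,\xi_i,\partial_i,\Psi_i,\Theta_i$. Put $\lambda_i=16t_i$, and let $\mathbf E=E_1\times E_2\times E_3$ over $k_3$.

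By its Newton polygon, the equation
$$(1-\lambda_2)a^2-(\lambda_1-\lambda_2+\lambda_3)a+\lambda_1\lambda_3=0$$
has a root $a\in k_3$ with $v_3(a)=1$. Put $b=\lambda_2/(\lambda_1-a+a\lambda_2)$. Then $b$ is a unit for $v_3$ with residue $t_2/t_1$, and
$$\lambda_2=\frac{b(\lambda_1-a)}{1-ab},\qquad \lambda_3=\frac{a(1-b)}{1-ab}.$$
In particular, $\lambda_1,a,b$ are algebraically independent over $k$. Consider the three coordinates
$$x_1=x,\qquad x_2=\frac{\lambda_1-a}{x-a},\qquad x_3=\frac{(1-b)x}{1-bx}$$
on $\bP^1$. Let $\Lambda$ be the Galois extension of $k_3(x)$ generated by solutions $u_i,w_i$ of
$$h(u_i)=x_i,\qquad h(w_i)=\lambda_i/x_i\qquad(i=1,2,3),$$
and let $\widetilde C$ be the smooth projective curve with function field $\Lambda$. We obtain a morphism $f=(f_1,f_2,f_3)\colon\widetilde C\to\mathbf E$ and a cycle
$$c=f_*[\widetilde C]\in\CH^2(\mathbf E).$$

Direct substitution gives
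\begin{align*}
r(u_1)^2&=1-x, & r(u_2)^2&=\frac{x-\lambda_1}{x-a}, & r(u_3)^2&=\frac{1-x}{1-bx},\\
r(w_1)^2&=\frac{x-\lambda_1}{x}, & r(w_2)^2&=\frac{1-bx}{1-ab}, & r(w_3)^2&=\frac{x-a}{(1-ab)x}.
\end{align*}
Setting $y_i=r(u_i)r(w_i)$, we find that
\begin{equation}\label{product}
y_1y_2y_3=\pm\frac{(1-x)(x-\lambda_1)}{(1-ab)x}\ \in k_3(x).
\end{equation}
Let $C_0$ be the curve with function field $k_3(x,y_1,y_2,y_3)$. It is a $(\mathbb Z/2)^2$-cover of $\bP^1$ branched over the six points $0,1,\infty,\lambda_1,a,1/b$, so it has genus three. The function field of $E_i/\iota$ is $k_3(x,y_i)$. Hence the composition of $f$ with the isogeny
$$\phi\colon\mathbf E\to\mathbf E'=\prod_iE_i/\iota$$
factors through $C_0$.

\subsection{Main result}
We shall prove a statement that is stronger than faithfulness.

\begin{definition}\label{split}
Let $Y$ be smooth and projective over an algebraically closed extension $\Omega$ of $k$. A class $\zeta\in\CH^q(Y)$ is \emph{split over $k$} if there are linear maps
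$$\rho_X\colon\CH^{p+q}(Y\times X_\Omega)\to\CH^p(X),$$
one for each $p$ and each smooth projective $X$ over $k$, such that
\begin{itemize}
\item[(a)] $\rho_X$ preserves algebraic triviality;
\item[(b)] $\rho_X(\alpha\times z)=\rho_\pt(\alpha)\,z$ for all $\alpha\in\CH^q(Y)$ and $z\in\CH^p(X)$;
\item[(c)] the rational number $\rho_\pt(\zeta)$ is not zero.
\end{itemize}
\end{definition}

If $\zeta$ is split, then $z\mapsto\zeta\times z$ is injective both on $\CH(X)$ and on $A(X)$. By (a), being split depends only on the class of $\zeta$ in $A(Y)$. If the image of $\zeta$ under a correspondence, a field extension or a specialization over $k$ is split, then so is $\zeta$: compose $\rho_X$ with the same operation on the product with $X$.

\begin{proposition}\label{key}
The cycle $c-c^-$ on $\mathbf E$ is split over $k$.
\end{proposition}

We first deduce the theorem from this proposition.

\begin{theorem}\label{generic}
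Let $g\ge3$, let $\Omega$ be an algebraic closure of $k(\mc M_g)$, and let $C/\Omega$ be the corresponding curve. Then $C-C^-$ is split over $k$.
\end{theorem}

\begin{proof}
Up to translation, the map $C_0\to\mathbf E'$ extends to a homomorphism $\psi\colon J(C_0)\to\mathbf E'$. Let $d$ be the degree of $\widetilde C\to C_0$. Translations act trivially modulo algebraic equivalence, so
$$d\,\phi^*\psi_*[C_0]=\phi^*\phi_*c=8c\quad\text{in }A(\mathbf E).$$
The correspondence $\phi^*\psi_*$ commutes with $-1$. Hence $C_0-C_0^-$ is split over $k$, by Proposition \ref{key}.

Now extend the ground field of $\mc M_g$ to $k_3$, and specialize $C$ to a curve of compact type $C_0\cup C'$, where $C'$ is smooth of genus $g-3$. (If $g=3$, omit $C'$.) The Jacobian specializes to $J(C_0)\times J(C')$. Modulo algebraic equivalence, $C-C^-$ specializes to
$$(C_0-C_0^-)\times[0]+[0]\times(C'-C'^-).$$
The push-forward of this cycle to $J(C_0)$ is $C_0-C_0^-$. Therefore $C-C^-$ is split.
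\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a model $X_k$ of $X$ over a countable algebraically closed field $k\subset\C$, so that $A(X_k)=A(X)$. Suppose that the moduli point of $C$ lies on none of the countably many proper closed subsets of $\mc M_g$ defined over $k$. Then $C$ is obtained from the curve of Theorem \ref{generic} through a $k$-embedding $\Omega\subset\C$. The result follows, because extension of scalars from $\Omega$ to $\C$ does not change $A(J\times X)$.
\end{proof}

Proposition \ref{key} rests on three lemmas. We state them now and prove them after the proposition.

\begin{lemma}\label{killed}
We have $\{t\}\,\xi=0$ in $\CH^3(E,3)$.
\end{lemma}

\begin{lemma}\label{period}
Let $Y$ be smooth and projective over $k$, let $O$ be a place of a field $F$, and let $\gamma\in\CH^p(E_F\times Y_F,n)$ be odd. Then $\partial_O(\{t\}\gamma)=0$, where the residue is that of the family $\mc G\times Y$.
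\end{lemma}

\begin{lemma}\label{value}
In $\CH^2(E_1,2)$ we have $\Psi_2\Psi_3(c)=\pm\deg(f_1)\,\xi_1$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{key}]
We first show that $\Psi$ and $\Theta$ preserve algebraic triviality. Let $\Gamma$ be a class on $T\times E_K\times Y_K$, where $T$ is a smooth connected curve over $K$, and let $s_0,s_1\in T(K)$. These data are defined over a finite extension of $k(t)$.

By Lemma \ref{killed} and the projection formula, the class $\gamma=\pr_*(\xi\Gamma)$ satisfies $\{t\}\gamma=0$. Moreover $\partial\gamma_s=\Psi(\Gamma_s)$. By Proposition \ref{rigidity}, $\Psi(\Gamma_{s_1}-\Gamma_{s_0})$ is algebraically trivial.

By Lemma \ref{period}, the class $\varepsilon\Gamma$ satisfies \eqref{adm} for the family $\mc G\times Y$. Hence $\partial\,\varepsilon(\Gamma_{s_1}-\Gamma_{s_0})$ is algebraically trivial on $\Gm\times Y$. By (R1), $\partial_{u=0}$ commutes with restriction to the fibres of a family, so it preserves algebraic triviality. Thus $\Theta(\Gamma_{s_1}-\Gamma_{s_0})$ is algebraically trivial.

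Now define $\rho_X$ as the composition
\begin{align*}
\CH^{p+2}(\mathbf E\times X_{k_3})
&\xrightarrow{\ \Psi_3\ }\CH^{p+2}(E_1\times E_2\times X_{k_2},1)\\
&\xrightarrow{\ \Psi_2\ }\CH^{p+2}(E_1\times X_{k_1},2)
\xrightarrow{\ \Theta_1\ }\CH^p(X).
\end{align*}
Here the three operators are taken over the ground fields $k_2$, $k_1$ and $k$, respectively. Condition (a) of Definition \ref{split} has just been proved, and (b) follows from Section \ref{operators}. Each operator changes sign under the involution $-1$ of its own factor, so $\rho_\pt(c^-)=-\rho_\pt(c)$. By Lemma \ref{value} and \eqref{thetaxi},
$$\rho_\pt(c-c^-)=\pm2\deg(f_1)\ne0. \qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{killed}]
On $E\setminus Z$, equation \eqref{curve} gives
\begin{equation}\label{tsymbol}
\{t\}=\{u\}+\{w\}-2\{1+u\}-2\{1+w\}.
\end{equation}
By \eqref{steinberg}, each term on the right kills $\{u,w\}$. Hence $\{t\}\xi$ vanishes on $E\setminus Z$. By localization, it is a sum of classes pushed forward from the four rational points of $Z$. Each of these points is fixed by one of the involutions $u\mapsto1/u$ and $w\mapsto1/w$, and both involutions act by $-1$ on odd classes. So $\varepsilon$ kills each summand. Since $\{t\}\xi$ is odd, it is zero.
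\end{proof}

\begin{proof}[Proof of Lemma \ref{period}]
Let $\kappa$ be the residue field of $O$. On $\mc E_O\times Y$, let $\partial'$ and $\partial''$ be the residues along the open sides $w=0$ and $u=0$ of the square. These sides are copies of $\Gm\times Y_\kappa$, with coordinates $u$ and $w$, and $\partial'$ is a non-zero multiple of $\partial_O$.

The involution $u\mapsto1/u$ preserves the first side. It acts by $+1$ and $-1$ on the two summands of \eqref{gm}. The same holds for $w\mapsto1/w$ and the second side. As $\gamma$ and $\{t\}\gamma$ are odd, there are classes $\beta,\beta',\beta''$ on $Y_\kappa$ with
$$\partial'(\{t\}\gamma)=\{u\}\beta,\qquad \partial'\gamma=\{u\}\beta',\qquad\partial''\gamma=\{w\}\beta''.$$
We must show that $\beta=0$.

Consider the class $\{w\}\gamma$ near the corner $u=w=0$, where it is defined off the two sides. By (R2) and \eqref{steinberg},
$$\partial''(\{w\}\gamma)=-\{w,w\}\beta''=0.$$
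To compute the other residue, solve \eqref{tsymbol} for $\{w\}$. Since $1+w=1$ on the first side, we get
$$\partial'(\{w\}\gamma)=\{u\}\beta+\{u,u\}\beta'-2\{1+u,u\}\beta'=\{u\}\beta.$$
The residues of these two classes at the corner are $0$ and $\beta$. Their sum vanishes by (R4), so $\beta=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{value}]
The curves $E_1,E_2$ and the class $\xi_2$ are defined over $k_2$. By (R2), (R3) and the projection formula,
$$\Psi_2\Psi_3(c)=\partial_2\partial_3\,f_{1*}(f_2^*\xi_2\cdot f_3^*\xi_3).$$
By Section \ref{hcg}, it suffices to compute this class at the generic point of $E_1$. There $f_{1*}$ becomes the norm $\mathrm N$ of $\Lambda/k_3(E_1)$. The map $\partial_i$ becomes the tame symbol of the Gauss extension of $v_i$ to $k_i(E_1)$, normalized by $v_i(t_i)=1$; its residue field is $k_{i-1}(E_1)$. Thus we have to compute $\partial_2\partial_3\mathrm N(\sigma)$, where
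$$\sigma=\{u_2,w_2,u_3,w_3\}\in K_4^M(\Lambda).$$

An automorphism of $\Lambda/k_3(x)$ fixes or inverts each of the six functions $u_i,w_i$. By \eqref{product}, it inverts an even number of them. Hence $\mathrm{Gal}(\Lambda/k_3(E_1))$ fixes $\sigma$, and the image of $\mathrm N(\sigma)$ in $K^M_4(\Lambda)$ is $\deg(f_1)\,\sigma$.

Extend the first Gauss valuation to $\Lambda$, with residue field $\Lambda'$, and the second to $\Lambda'$, with residue field $\Lambda''$. We keep the names $v_3$ and $v_2$. Normalized tame symbols commute with extension of valued fields. Also, $K_2^M(k_1(E_1))\to K_2^M(\Lambda'')$ is injective, because the extension is finite and the coefficients are rational. It is therefore enough to show that $\partial_2\partial_3\sigma=\pm\{u_1,w_1\}$ in $K_2^M(\Lambda'')$.

For any valuation $v$ trivial on $k$, we have $v(h(u))=|v(u)|$ if $v(u)\ne0$, and $v(h(u))\le0$ if $v(u)=0$. For $v_3$, the functions $x_2$, $\lambda_2/x_2$ and $x_3$ are units, while $\lambda_3/x_3$ has valuation one. So $u_2,w_2,u_3$ are units and $v_3(w_3)=\pm1$. This gives
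$$\partial_3\sigma=\pm\{u_2,w_2,u_3\}.$$
In $\Lambda'$ we have $a=0$ and $b=t_2/t_1$. For $v_2$, the functions $x_2$ and $x_3$ are units, while $\lambda_2/x_2$ has valuation one. So $u_2,u_3$ are units and $v_2(w_2)=\pm1$. This gives
$$\partial_2\partial_3\sigma=\pm\{u_2,u_3\}.$$
Finally, in $\Lambda''$ we have $a=b=0$, so that $h(u_2)=\lambda_1/x=h(w_1)$ and $h(u_3)=x=h(u_1)$. Hence $u_2=w_1^{\pm1}$ and $u_3=u_1^{\pm1}$, and $\{u_2,u_3\}=\pm\{u_1,w_1\}$.
\end{proof}

\begin{remark}
In Theorem \ref{main}, the curve has to be chosen after $X$. By [KS], a cycle $\zeta$ on an abelian variety with $\zeta^-=-\zeta$ has a vanishing exterior power. If $m\ge0$ is the largest integer with $(C-C^-)^{\times m}\ne0$ in $A(J^m)$, then $C-C^-$ is not faithful on $J^m$. The hypothesis $g\ge3$ is also necessary, since the Ceresa cycle is algebraically trivial for $g\le2$.
\end{remark}

\section{Applications to cycles on abelian varieties.}\label{SecAppl}

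\begin{proof}[Proof of Theorem \ref{nori}]
We use the following output of Nori's construction [No89]; see also [To, \S3]. There are a subfield $F\subset\Omega$ containing $\C$ over which $B$ is defined, generic curves $C_1,C_2,\ldots$ of genus three over $\Omega$, and isogenies $J(C_i)\to B$, with this property: $\mathrm{Gal}(\Omega/F)$ acts on the images $\nu_i\in\Griff^2(B)$ of the Ceresa cycles through pairwise distinct characters $\chi_i$ with values $\pm1$.

An isogeny induces an invertible correspondence. So each $\nu_i$ is split over $\C$, by Theorem \ref{generic}. For $z\in A(X)$, the Galois group acts on $\nu_i\times z$ through $\chi_i$. Hence a relation $\sum_i\nu_i\times z_i=0$ forces $\nu_i\times z_i=0$ for every $i$, and then $z_i=0$. We take $N$ to be the span of the $\nu_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{taut}]
Let $C'$ be a curve of genus $g$. By Theorem \ref{main}, there is a curve $C$ of genus three whose Ceresa cycle is faithful on $J(C')$. Write $p_i$ and $p_i'$ for the tautological classes of $C$ and $C'$. In genus three we have $C-C^-=2C_{(1)}$. Since $\mc F$ is an invertible correspondence, $p_2$ is faithful on $J(C')$.

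Specialize a very general curve of genus $g+3$ to $C\cup C'$. Its $i$-th tautological class specializes to $p_i\times1+1\times p_i'$. On the threefold $J(C)$ we have $p_2^2=0$, $p_1p_2=0$ and $p_i=0$ for $i\ge3$, because each of these classes either has codimension greater than three or is a zero-cycle of degree zero. By Taylor's formula, the relation $R$ specializes to
$$\sum_{j\ge0}\frac{p_1^j}{j!}\times\frac{\partial^jR}{\partial x_1^j}(p')\ +\ p_2\times\frac{\partial R}{\partial x_2}(p')=0.$$
The involution $(-1)\times\mathrm{id}$ fixes the first sum and changes the sign of the last term. So the last term vanishes, and faithfulness gives $(\partial R/\partial x_2)(p')=0$.
\end{proof}

\subsection*{Example 1}
If $z$ is homologically trivial, then $(C-C^-)\times z$ has trivial Abel--Jacobi invariant. So the whole Griffiths group of any $X$ embeds in the Abel--Jacobi kernel of $\Griff(J\times X)$. The construction can be repeated. If $X$ is an abelian variety and $J_1,\ldots,J_m$ are very general Jacobians of genus three, we obtain embeddings
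$$A^p(X)_{(s)}\hookrightarrow A^{p+2m}(J_1\times\cdots\times J_m\times X)_{(s+m)}$$
for all $p$ and $s$. By Proposition \ref{key}, each $J_i$ may be replaced by a product of three very general elliptic curves.

\subsection*{Example 2}
The Gross--Schoen modified diagonal in $C^3$ is also split when $C$ is generic of genus $g\ge3$. Its push-forward by the sum map $C^3\to J$ is $3_*[C]-3\cdot2_*[C]+3[C]$, whose component of Beauville degree one is $6C_{(1)}$. The specialization and projection in the proof of Theorem \ref{generic} take $C_{(1)}$ to $\frac12(C_0-C_0^-)$, which is split. Thus Theorem \ref{main} also holds with the modified diagonal in place of the Ceresa cycle, the target being $\Griff^{p+2}(C^3\times X)$.

\end{document}
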